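\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}

\newcommand{\Type}{\mathrm{Type}}
\newcommand{\Elem}{\mathrm{Elem}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\refl}{\mathsf{refl}}
\newcommand{\ap}{\mathsf{ap}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\lift}{\mathsf{lift}}
\newcommand{\fil}{\mathsf{fill}}
\newcommand{\Fill}{\mathsf{Fill}}
\newcommand{\isContr}{\mathsf{isContr}}
\newcommand{\Corr}{\mathsf{Corr}}
\newcommand{\corr}{\mathsf{corr}}
\newcommand{\Glue}{\mathsf{Glue}}
\newcommand{\unglue}{\mathsf{unglue}}
\newcommand{\El}{\mathsf{El}}
\newcommand{\iU}{\mathsf{U}}
\newcommand{\iN}{\mathsf{N}}
\newcommand{\zero}{\mathsf{0}}
\newcommand{\suc}{\mathsf{S}}
\newcommand{\Sone}{\mathsf{S}^1}
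\newcommand{\base}{\mathsf{base}}
\newcommand{\lp}{\mathsf{loop}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cube}{\square}
\newcommand{\obox}{{\sqcap}}

\title{Canonicity for higher observational type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{higher observational type theory, univalence, canonicity, sconing, affine cubical sets}

\begin{document}

\begin{abstract}
Higher observational type theory is a proposal of Altenkirch, Kaposi, and Shulman for a univalent type theory that computes without an interval. Identity types are determined by the type formers, and paths in the universe are introduced by one-to-one correspondences. We give a complete system of rules for such a theory and prove that it is consistent and satisfies \emph{canonicity}: every closed natural number is judgmentally equal to a numeral. The main new ingredient is an introduction rule for cubes of every dimension in the universe, from which we define transport in all iterated identity types of the universe. The proof is a constructive sconing argument in affine cubical sets. It applies whether the rules for identity types are definitional isomorphisms or equalities of types, and it extends to the circle.
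\end{abstract}

\maketitle

\section*{Introduction}

A type theory satisfies \emph{canonicity} if each closed term of type $\iN$ is judgmentally equal to a numeral. Adding univalence~\cite{UF} as an axiom destroys this property, and cubical type theory~\cite{CCHM} restores it. This was proved by Huber~\cite{Huber}, and again by Coquand, Huber, and Sattler~\cite{CHS} with a sconing argument. Sterling and Angiuli~\cite{SA} went on to prove normalization for a cartesian variant. For the axiomatic theory one has homotopy canonicity, announced by Kapulkin and Sattler and proved constructively by Bocquet~\cite{Bocquet}, in which the numeral is reached only up to a path. The price of the cubical solution is a new layer of syntax, with interval variables, face formulas, and partial elements. This layer comes in several versions, whose relations to each other and to ordinary type theory are a subject of their own~\cite{CS,Kraus}.

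An older idea is to explain equality by cases on the type. Two pairs are equal when their components are, two functions are equal when they send equal arguments to equal values, and two types are equal when they are equivalent. With proof-irrelevant equality, and so without the last clause, this is observational type theory~\cite{AMS,PT}. Licata and Harper~\cite{LH} proved canonicity for a two-dimensional theory of this kind. The version in all dimensions was begun by Altenkirch and Kaposi~\cite{AK} and proposed as \emph{higher observational type theory} by Altenkirch, Kaposi, and Shulman~\cite{AKS,Shulman}. It is the basis of the proof assistant Narya~\cite{Narya}.

The purpose of that proposal is to make univalence compute. Altenkirch, Chamoun, Kaposi, and Shulman~\cite{ACKS} proved canonicity for an underlying theory of internal parametricity, which has no transport and is not univalent. To our knowledge, no canonicity proof for the univalent theory has appeared, nor a complete list of its computation rules. We supply both.

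\begin{mainthm}
The higher observational type theory of Section~\ref{sec:ocwf}, with dependent sums and products, natural numbers, and a hierarchy of universes, proves function extensionality and univalence. It is consistent, and each of its closed terms of type $\iN$ is judgmentally equal to exactly one numeral.
\end{mainthm}

The characteristic rules are shown in Figure~\ref{fig:rules}. The theory has no interval variables and no face formulas. Dimensions occur only as external indices of rules, as universe levels do.

\begin{figure}[ht]
\begin{align*}
\Id_{\Sigma(A,B)}(w_0,w_1) &\;\cong\; \textstyle\sum_{p:\Id_A(w_0.1,\,w_1.1)} \Id^B_p(w_0.2,w_1.2)\\
\Id_{\Pi(A,B)}(f_0,f_1) &\;\cong\; \textstyle\prod_{a_0,a_1:A,\ p:\Id_A(a_0,a_1)} \Id^B_p(f_0\,a_0,f_1\,a_1)\\
\Glue_1(R,c) &\;:\; \Id_{\iU}(A,B)\\
\Id^{\El}_{\Glue_1(R,c)}(a,b) &\;\cong\; R(a,b)\\
\tr_{\Glue_1(R,c)}(a) &\;=\; \bigl(\text{the centre of $\textstyle\sum_{b:B}R(a,b)$ given by $c$}\bigr).1
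\end{align*}
\caption{Some rules in dimension one. Here $\cong$ is a definitional isomorphism, and $c$ proves that the correspondence $R$ is one-to-one.}
\label{fig:rules}
\end{figure}

We also treat two extensions.
\begin{itemize}
\item The isomorphisms in Figure~\ref{fig:rules} may be replaced by judgmental equalities of types (Section~\ref{sec:strict}).
\item The theory may be extended by the circle (Section~\ref{sec:circle}).
\end{itemize}
We do not prove normalization or decidability of type checking.

\subsection*{The universe}

Each type must have transport, and so must each of its iterated identity types. For sums and products this is a recursion, because their identity types are again sums and products. The difficulty is the universe. A path in $\iU$ gives a one-to-one correspondence and conversely, but the round trip does not return the original path. Transport in the type of correspondences therefore produces a square in $\iU$ with the wrong boundary.

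We add a constructor $\Glue_n$ for every $n\geq1$, which turns an $n$-dimensional one-to-one correspondence into an $n$-cube in $\iU$ with a prescribed boundary. The error made by $\Glue_n$ can be corrected by $\Glue_{n+1}$. This gives a short construction of all the transport operations of $\iU$ (Theorem~\ref{thm:universe}). A single scheme of equations says how transport computes on the new constructors, and this scheme is exactly what the sconing argument needs.

The plan of that argument comes from~\cite[Section~6]{CHS}, which builds on~\cite{Coquand}: a type is given a computability family, together with a witness, stored by means of a right adjoint~\cite{LOPS}, that its filling operations are computable. We rely on several other ideas. The path functor on contexts follows~\cite{BM,AK,ACKS}. Filling structures and their closure under sums and products come from the work on higher observational type theory~\cite{Shulman,Narya}. So do the proposal to use affine cubical sets with a right adjoint as semantics, and the use of partial bijections to index the components of a cube of filling structures. Affine cubical sets were introduced to type theory by Bezem, Coquand, and Huber~\cite{BCH1,BCH2}, who built a univalent universe in them for a more symmetric notion of filling. Lemma~\ref{lem:extend} is an $n$-dimensional form of the constructions behind the Gel types and the extent operator of~\cite{BCM,CH}; Narya also has higher-dimensional Gel types, which do not carry transport.

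\subsection*{Setting}

The metatheory is constructive set theory with Grothendieck universes indexed by $0,1,\dots,\omega$. The sign $=$ always means equality in a model, that is, judgmental equality.

\section{Observational categories with families}
\label{sec:ocwf}

We present the theory through its models. We use categories with families (cwfs) as in~\cite[Section~1.1]{CHS}. There is a category of contexts with terminal object $1$, there are presheaves $\Type$ and $\Elem$ with context extension $\Gamma.A$, and $\Type$ has a cumulative sequence of subpresheaves $\Type_i$ of types of level $i$. Dependent sums and products satisfy the $\eta$-rules and preserve levels. Operations on types and elements are stable under substitution.

We use named variables, write a closed type $A$ also for the context $1.A$, and package telescopes as iterated sums when convenient. An \emph{isomorphism} $A\cong B$ of types over $\Gamma$ is an isomorphism $\Gamma.A\cong\Gamma.B$ over $\Gamma$.

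\subsection{Cubes}

The objects of the \emph{affine cube category} are finite sets of \emph{directions}. A map $K\to I$ is a function $\rho$ from $I$ to $K\sqcup\{0,1\}$ that is injective on $\rho^{-1}(K)$. Disjoint union is a symmetric monoidal structure. Officially we use the strict monoidal skeleton with objects $n=\{1,\dots,n\}$. Thus sets of directions are linearly ordered, and subsets carry the induced order.

A \emph{face} of the $I$-cube is a partial function from $I$ to $\{0,1\}$. Its dimension is the number of directions it leaves free, and it is a \emph{facet} if it fixes exactly one. A \emph{shape} is a set of faces closed under subfaces. We write $\cube^I$ for the shape of all faces and $\partial\cube^I$ for that of all proper faces. An \emph{open box} is $\partial\cube^I$ with one facet, the \emph{lid}, removed. The standard open boxes are
\[
\obox_{m,b}=(\partial\cube^m\times\cube^1)\cup(\cube^m\times\{b\})\subseteq\cube^{m+1}
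\qquad(m\geq0,\ b\in\{0,1\}).
\]

A \emph{cube action} on a category is a strict monoidal action of the opposite of the affine cube category. It consists of an endofunctor $P$ and a natural transformation $P^I\to P^K$ for each map $K\to I$, compatibly with composition and disjoint union. These transformations are generated by the \emph{endpoints} $e_0,e_1\colon P\Gamma\to\Gamma$, the \emph{reflexivity} $r\colon\Gamma\to P\Gamma$, and the \emph{symmetry} $PP\Gamma\to PP\Gamma$. We number the directions of $P^n\Gamma$ starting from the innermost copy of $P$.

\subsection{Parametric categories with families}

A \emph{parametric cwf} is a cwf with dependent sums and products and the following structure.
\begin{itemize}
\item \textbf{Paths.} The category of contexts has a cube action, and $P1$ is terminal.

\item \textbf{Identity types.} For $A$ in $\Type(\Gamma)$, we have a type $A^=(\gamma,a_0,a_1)$ in the context $(\gamma:P\Gamma,\ a_0:A(e_0\gamma),\ a_1:A(e_1\gamma))$, of level $i$ if $A$ is. Stability under substitution means $(A\sigma)^=(\delta,a_0,a_1)=A^=((P\sigma)\delta,a_0,a_1)$. The map from $P(\Gamma.A)$ to this context, given by the projection and the endpoints, lifts to a specified isomorphism
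\begin{equation}\label{eq:ext}
P(\Gamma.A)\;\cong\;(\gamma,\ a_0,\ a_1,\ a_2:A^=(\gamma,a_0,a_1)),
\end{equation}
natural in $\Gamma$. We leave it implicit. Applying $P$ to an element $a$ of $A$ gives an element $a^=(\gamma)$ of $A^=(\gamma,a(e_0\gamma),a(e_1\gamma))$.

\item \textbf{Paths of functions.} Let $\bar A(\gamma)$ be the type of triples $\bar a=(a_0,a_1,a_2)$ as in~\eqref{eq:ext}. Applying $P$ to function application gives a map
\[
\theta_\Pi\colon\Pi(A,B)^=(\gamma,f_0,f_1)\longrightarrow
\textstyle\prod_{\bar a:\bar A(\gamma)}B^=((\gamma,\bar a),f_0\,a_0,f_1\,a_1).
\]
We require it to be an isomorphism.

\item \textbf{Natural numbers.} We have a closed type $\iN$ of level $0$ with $\zero\colon1\to\iN$ and $\suc\colon\iN\to\iN$. For each $m\geq0$, the telescope $P^m\iN$ has, in every context, the usual dependent eliminator with its two computation rules, for the constructors $P^m\zero$ and $P^m\suc$.
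\end{itemize}
For $m=1$, the last rule says that $\iN^=$ is the inductive family generated by $\zero^=$ and $\suc^=$. Sums need no rule: applying $P$ to $\Gamma.\Sigma(A,B)\cong\Gamma.A.B$ gives an isomorphism
\[
\theta_\Sigma\colon\Sigma(A,B)^=(\gamma,(a_0,b_0),(a_1,b_1))\cong
\textstyle\sum_{a_2:A^=(\gamma,a_0,a_1)}B^=((\gamma,\bar a),b_0,b_1).
\]
Likewise, an isomorphism of types induces an isomorphism of their identity types.

The familiar notation is obtained by keeping the ambient context fixed. For $\gamma:\Gamma$, a type $B$ over $\Gamma.A$, and an element $t$ of $B$, we put
\begin{align*}
\Id_A(a_0,a_1)&=A^=(r\gamma,a_0,a_1), & \refl\,a&=a^=(r\gamma),\\
\Id^B_p(b_0,b_1)&=B^=((r\gamma,a_0,a_1,p),b_0,b_1), & \ap_t(p)&=t^=(r\gamma,a_0,a_1,p).
\end{align*}
Since $P$ is a functor and $r$ is natural, $\ap$ is strictly functorial and preserves $\refl$, and $\Id^B_p$ equals $\Id_B$ when $p$ is $\refl$ or $B$ is constant. We define $\isContr(A)$ as $\sum_{c:A}\prod_{a:A}\Id_A(c,a)$.

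We need a notation for iterated identity types. Put $A^{(0)}=A$ and $A^{(n+1)}=(A^{(n)})^=$. For a shape $K\subseteq\cube^I$, a \emph{$K$-diagram} in $A$, in a context $\Delta$, consists of $\gamma\colon\Delta\to P^I\Gamma$ and, for each face $\Phi\in K$ of dimension $d$, a lift $a_\Phi\colon\Delta\to P^d(\Gamma.A)$ of the $\Phi$-face of $\gamma$. The lifts must be compatible with subfaces.

\begin{lem}\label{lem:shapes}
\leavevmode
\begin{enumerate}
\item The $K$-diagrams are classified by a context $A^K$ that extends $P^I\Gamma$ by one variable for each face of $K$. The variable of a face of dimension $d$ has as its type an instance of $A^{(d)}$, which mentions only that face of $\gamma$ and the variables of its proper subfaces. In particular, $A^{\partial\cube^n}.A^{(n)}\cong A^{\cube^n}\cong P^n(\Gamma.A)$.
\item We have $P^J(A^K)\cong A^{K\times\cube^J}$.
\item Let $K\subseteq L$, and let $C$ be a type over $A^K$ with $A^K.C\cong A^L$ over $A^K$. For $K'\subseteq\cube^J$ we have $C^{K'}\cong A^{(K\times\cube^J)\cup(L\times K')}$.
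\end{enumerate}
\end{lem}

\begin{proof}
By the naturality of~\eqref{eq:ext}, $P$ preserves pullbacks of context projections. We prove (1), together with (2) for a single direction, by induction on the dimension of $K$ and then on its number of faces. Adding a face of dimension $d$ whose proper subfaces are present is a pullback of the projection $P^d(\Gamma.A)\to A^{\partial\cube^d}$. Applying $P$ to this pullback proves (2) for the enlarged shape. To pass to the next dimension, apply~\eqref{eq:ext} to $A^{(d)}$. It exhibits $P^{d+1}(\Gamma.A)$ as the extension by $A^{(d+1)}$ of the context that consists of $P(A^{\partial\cube^d})$ and two variables of type $A^{(d)}$. This context classifies $\partial\cube^{d+1}$-diagrams. The general case of (2) follows by iteration, and (3) follows from (2) by comparing universal properties.
\end{proof}

We fix once and for all an order in which the variables of each shape are listed. For $g\colon\Delta\to P^I\Gamma$, we write $g^*A^K$ for the pullback of $A^K$ to $\Delta$.

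\subsection{Filling structures}
\label{sec:filling}

Fix a parametric cwf and a type $A$ over $\Gamma$. An \emph{extension operator} for $K\subseteq\cube^I$ is a section of $A^{\cube^I}\to A^K$. An extension operator \emph{over $g$} is a section of $g^*A^{\cube^I}\to g^*A^K$.
\begin{itemize}
\item A \emph{transport structure} on $A$ assigns to $\gamma:P\Gamma$ and $a:A(e_0\gamma)$ elements $\tr_\gamma(a):A(e_1\gamma)$ and $\lift_\gamma(a):A^=(\gamma,a,\tr_\gamma(a))$, and has two similar operations in the opposite direction.
\item A \emph{filling structure} on $A$ is a transport structure on each $A^{(m)}$. Equivalently, it consists of an extension operator $\fil_{m,b}$ for each $\obox_{m,b}$. A \emph{fibrant type} is a type with a filling structure.
\item A \emph{trivial structure} on $A$ is an element of each $A^{(m)}$, that is, an extension operator for each $\partial\cube^m$.
\end{itemize}
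No equations relate the operators for different $m$. A filling structure fills every open box: we use the symmetries to move the direction of the lid to the last place, keeping the order of the others. All three kinds of structure pull back along substitutions and transfer along isomorphisms. If $A$ is fibrant, then so is $A^=$, by shifting $m$, and hence so is $\Id_A$.

The constructions in this subsection and the next are explicit terms in the given data. They therefore commute with substitution and with strict morphisms of parametric cwfs. We describe transport only from $0$ to $1$; the other direction is obtained by exchanging the endpoints.

For an open box $\obox\subseteq\cube^n$, let $\Fill_\obox(A)$ be the type over $A^\obox$ of pairs of a lid and an interior. Thus $A^\obox.\Fill_\obox(A)\cong A^{\cube^n}$.

\begin{lem}\label{lem:trivial}
\leavevmode
\begin{enumerate}
\item If $A$ is fibrant, then $\Fill_\obox(A)$ has a trivial structure.
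\item A trivial structure on $A$ gives an element of $\isContr(A)$.
\item If $A$ is fibrant, an element $(c,h)$ of $\isContr(A)$ gives a trivial structure on $A$ whose component in dimension $0$ is $c$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), by Lemma~\ref{lem:shapes}(3) we need an extension operator for each shape $(\obox\times\cube^m)\cup(\cube^n\times\partial\cube^m)$. This shape is an open box. For (2), use the components in dimensions $0$ and $1$.

For (3), regard $h$ as a map $\Gamma.A\to P(\Gamma.A)$ over $r$, with endpoints $c$ and the identity. Let $m\geq1$, and let $(\gamma,(a_\Phi)_\Phi)$ be a $\partial\cube^m$-diagram. The cubes $(P^{\dim\Phi}h)\,a_\Phi$ and $(P^mc)\,\gamma$ form a diagram over $(P^mr)\,\gamma$ of shape $(\cube^1\times\partial\cube^m)\cup(\{0\}\times\cube^m)$. Fill this open box. Its lid lies over $\gamma$ and has the required boundary.
\end{proof}

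\begin{lem}\label{lem:sigmapi}
If $A$ over $\Gamma$ and $B$ over $\Gamma.A$ have transport structures, then so does $\Sigma(A,B)$. If they are fibrant, then so are $\Sigma(A,B)$ and $\Pi(A,B)$.
\end{lem}

\begin{proof}
To transport a pair $(a,b)$ along $\gamma$, transport $a$ along $\gamma$, then transport $b$ along the lift of $a$, and pair the two lifts using $\theta_\Sigma$. For fibrant $A$ and $B$, we define transport on $\Sigma(A,B)^{(m)}$ by induction on $m$, for all $\Gamma,A,B$ at once. In the inductive step, $\theta_\Sigma$ identifies $\Sigma(A,B)^=$ with a sum of fibrant types, and we transfer the structure given by the induction hypothesis.

For products the same induction applies, using $\theta_\Pi$ and the fibrancy of $\bar A$. It remains to treat $m=0$. Let $\gamma:P\Gamma$, let $f_0$ be a function over $e_0\gamma$, and let $a_1:A(e_1\gamma)$. By Lemma~\ref{lem:trivial}, the type $S=\sum_{a_0}A^=(\gamma,a_0,a_1)$ has a centre $s_0$ and paths $h(s):\Id_S(s_0,s)$. For $s:S$ and $b_1:B(e_1\gamma,a_1)$, put
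\[
C(s,b_1)=B^=((\gamma,s.1,a_1,s.2),f_0(s.1),b_1).
\]
This type is fibrant. Transport in $B$ gives $b_1$ and $c:C(s_0,b_1)$, and we define $f_1(a_1)=b_1$. Transporting $c$ along $h(s)$, with all other variables fixed, gives an element of $C(s,f_1(a_1))$ for every $s$. By $\theta_\Pi$, these elements form a path from $f_0$ to $f_1$ over $\gamma$.
\end{proof}

\subsection{Correspondences}
\label{sec:corr}

Still in a parametric cwf, let $\iU$ be a closed type and $\El$ a fibrant type over $\iU$. Assume that each $\El^{(n)}$ has a specified \emph{code}, that is, an element $u_n$ of $\iU$ in the context $\El^{\partial\cube^n}$ with $\El(u_n)=\El^{(n)}$. We do not assume that $\iU$ is fibrant.

Let $n\geq1$, and let $\beta:\iU^{\partial\cube^n}$ be the boundary of an $n$-cube of types. By Lemma~\ref{lem:shapes}(1), the variables of $\El^K$ for $K\subseteq\partial\cube^n$ depend only on such a boundary. For inhabited $K$ they form a fibrant type $T_K(\beta)$. We write $T(\beta)$ when $K=\partial\cube^n$.

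A \emph{correspondence} on $\beta$ is a function $R\colon T(\beta)\to\iU$. For an open box $\obox\subseteq\cube^n$ and $t:T_\obox(\beta)$, put
\[
\Fill_\obox(R,t)=\textstyle\sum_{a}\El(R(t,a)),
\]
where $a$ is the variable of the lid. We call $R$ \emph{one-to-one} if all these types are contractible. Formally, we define
\[
O(\beta,R)=\textstyle\prod_{\obox}\prod_{t:T_\obox(\beta)}\isContr(\Fill_\obox(R,t)),
\qquad
\Corr_n(\beta)=\textstyle\sum_{R\colon T(\beta)\to\iU}O(\beta,R),
\]
where the first product is the finite product over the $2n$ open boxes. The types $\Fill_\obox(R,t)$ and $O(\beta,R)$ are fibrant by Lemma~\ref{lem:sigmapi}. For $n=1$ we recover the usual one-to-one correspondences between two types.

A cube $X:\iU^{(n)}(\beta)$ gives the correspondence $t\mapsto u_n(X,t)$, which is one-to-one by Lemma~\ref{lem:trivial}. This defines $\corr_n\colon\iU^{(n)}(\beta)\to\Corr_n(\beta)$. A \emph{glueing structure} on $\iU$ consists, for each $n\geq1$, of a map in the other direction and an isomorphism of types:
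\[
\Glue_n\colon\Corr_n(\beta)\to\iU^{(n)}(\beta),
\qquad
\unglue_n\colon\El^{(n)}(\Glue_n(R,c),t)\cong\El(R\,t).
\]
Both are given in the generic context. So if $\Delta_n$ is the context $\iU^{\partial\cube^n}.\Corr_n$, then $\Glue_n$ is a substitution $\Delta_n\to P^n\iU$ over $\iU^{\partial\cube^n}$.

\begin{thm}[Fibrancy of the universe]\label{thm:universe}
A glueing structure on $\iU$ gives a filling structure on $\iU$.
\end{thm}

\begin{proof}
We need a transport structure on each $\iU^{(n)}$. Since $\iU$ is closed, for $n=0$ we take the identity, with $\refl$ as the lift. Let $n\geq1$, and let $\tau:P(\iU^{\partial\cube^n})$ be a path from $\beta_0$ to $\beta_1$.

We first define transport in $T(\beta)\to\iU$. For $t_1:T(\beta_1)$, the type $S=\sum_{t_0}T^=(\tau,t_0,t_1)$ has a trivial structure, which gives an element $s_0$ and a path in $\Id_S(s,s_0)$ for each $s$. Given $R_0$, put $R_1(t_1)=R_0(s_0.1)$. Applying $s\mapsto R_0(s.1)$ to these paths gives elements of $\Id_\iU(R_0(s.1),R_1(t_1))$. As $\iU$ is closed, $\Id_\iU$ is $\iU^=$, so by $\theta_\Pi$ these elements form a path from $R_0$ to $R_1$ over $\tau$. Since $O$ is fibrant, Lemma~\ref{lem:sigmapi} now gives a transport structure on $\Corr_n$.

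Let $X_0:\iU^{(n)}(\beta_0)$. Put $C_0=\corr_n(X_0)$ and $C_1=\tr_\tau(C_0)$, and let
\[
\widetilde X_0=\Glue_n(C_0),\qquad X_1=\Glue_n(C_1).
\]
Applying $P(\Glue_n)$ to the lift from $C_0$ to $C_1$ gives an $(n+1)$-cube in $\iU$ with boundary $(\tau,\widetilde X_0,X_1)$. Applying $\corr_{n+1}$ to this cube gives a one-to-one correspondence $\widetilde R$ on that boundary.

We must replace $\widetilde X_0$ by $X_0$. In the telescope $T(\tau,\widetilde X_0,X_1)$, the cube $\widetilde X_0$ occurs only in the type $\El^{(n)}(\widetilde X_0,t_0)$ of the variable of one facet, and the type of no other variable mentions that variable. We have
\[
\unglue_n\colon\El^{(n)}(\widetilde X_0,t_0)\cong\El(u_n(X_0,t_0))=\El^{(n)}(X_0,t_0).
\]
Precomposing $\widetilde R$ with the inverse of this isomorphism gives a correspondence $R$ on $(\tau,X_0,X_1)$. Each type $\Fill_\obox(R,t)$ is isomorphic to a type $\Fill_\obox(\widetilde R,\tilde t)$. The contractions therefore transfer and give $c:O((\tau,X_0,X_1),R)$. We put $\tr_\tau(X_0)=X_1$ and $\lift_\tau(X_0)=\Glue_{n+1}(R,c)$.
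\end{proof}

We also have to say how boxes of \emph{elements} are filled over a glued cube. The construction is stated for an arbitrary type, since we shall apply it before that type is known to be fibrant.

\begin{lem}\label{lem:kappa}
Let $E$ be a type over $\Theta$, and let $g\colon\Delta\to P^n\Theta$. Suppose given
\begin{enumerate}
\item[(i)] a filling structure on $g^*E^{(n)}$, as a type over $g^*E^{\partial\cube^n}$;
\item[(ii)] a trivial structure on $g^*\Fill_\obox(E)$, for each open box $\obox\subseteq\cube^n$.
\end{enumerate}
Then each open box $K\subseteq\cube^n\times\cube^l$ has an extension operator $\kappa_K$ over $P^lg$.
\end{lem}

\begin{proof}
If the direction of the lid is among the last $l$, then $K$ is $(\partial\cube^n\times\cube^l)\cup(\cube^n\times\obox)$ for an open box $\obox\subseteq\cube^l$, and we use (i). Otherwise $K$ is $(\obox\times\cube^l)\cup(\cube^n\times\partial\cube^l)$ for an open box $\obox\subseteq\cube^n$, and we use (ii). In both cases Lemma~\ref{lem:shapes}(3) identifies the contexts.
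\end{proof}

For $E=\El$ and $g=\Glue_n$, we obtain the hypotheses by transfer along $\unglue_n$. For (i) we transfer the filling structure of $\El(R\,t)$. For (ii) we transfer the trivial structure on $\Fill_\obox(R,t)$ that Lemma~\ref{lem:trivial}(3) produces from $c$. We call the resulting operators $\kappa_K$ the \emph{glue fillers}.

\subsection{Observational categories with families}
\label{sec:rules}

An \emph{observational cwf} is a parametric cwf with the following structure.
\begin{itemize}
\item \textbf{Transport.} Every type has a transport structure, stably under substitution. Applied to the types $A^{(m)}$, this gives a filling structure on every type $A$.
\item \textbf{Universes.} For each $i$ we have a closed type $\iU_i$ of level $i+1$ and a natural bijection $\Type_i(\Gamma)\cong\Elem(\Gamma,\iU_i)$. We write $\El$ for the generic type. The bijection provides codes for the types $\El^{(n)}$.
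\item \textbf{Glue types.} Each $\iU_i$ has a glueing structure.
\end{itemize}
Transport is subject to four schemes of computation rules.
\begin{itemize}
\item \textbf{Sums and products.} The filling structures of $\Sigma(A,B)$ and $\Pi(A,B)$ are those of Lemma~\ref{lem:sigmapi}.

\item \textbf{Natural numbers.} The constructors commute with filling. That is, $\fil_{m,b}$ sends the constant box on $\zero$ to $P^{m+1}\zero$, and $\fil_{m,b}(\suc\,w)=(P^{m+1}\suc)(\fil_{m,b}(w))$, where $\suc$ acts on each face of the box $w$.

\item \textbf{Universes.} The filling structure of $\iU_i$ is that of Theorem~\ref{thm:universe}.

\item \textbf{Glue types.} Let $I=\{1,\dots,n\}$ and $J=\{1,\dots,m+1\}$, let $b\in\{0,1\}$, and let $\pi$ be a partial injection from $I$ to $J$. Write $I'\subseteq I$ for the complement of its domain and $J'\subseteq J$ for the complement of its image. Then $\pi$ identifies $N=I\sqcup J'$ with $J\sqcup I'$. Consider the shapes
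\[
L=\obox_{m,b}\times\cube^{I'},\qquad K=L\cup(\cube^J\times\partial\cube^{I'})
\]
in $\cube^N$. The shape $K$ is an open box. Applying $P^{I'}$ to the operator $\fil_{m,b}$ of $\El$ gives an extension operator for $L$. Let $\varphi_\pi$ be its pullback along $P^{J'}(\Glue_n)\colon P^{J'}\Delta_n\to P^N\iU_i$. We require
\begin{equation}\label{eq:glue}
\varphi_\pi(w)=\kappa_K\bigl(\varphi_\pi(w)|_K\bigr),
\end{equation}
where $\kappa_K$ is the glue filler.
\end{itemize}

The injection $\pi$ records which directions of the glued cube are also directions of the box being filled. Although $\varphi_\pi$ occurs on both sides of~\eqref{eq:glue}, the right side uses it only on faces that fix a direction of $I'$. On such a face, $\Glue_n$ reduces to a face of its argument $\beta$. So the rule expresses filling over a glued cube in terms of the arguments of $\Glue_n$. For $n=1$, $m=0$, and $\pi$ total, it says that transport and lift along $\Glue_1(R,c)$ are given by the centre of contraction, as in Figure~\ref{fig:rules}.

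Morphisms of observational cwfs preserve all structure strictly. The notion is essentially algebraic, with countably many finitary operations and equations, so there is an initial observational cwf $\mathcal I$, and it lies in the lowest universe~\cite{PV}. By \emph{higher observational type theory} we mean the theory whose contexts, types, and terms, up to judgmental equality, are those of $\mathcal I$.

\begin{prop}\label{prop:univalence}
In an observational cwf, $\Id$ satisfies Martin-L\"of's elimination rule, with its computation rule holding up to a path. Function extensionality holds, and every universe is univalent. Each equivalence $f\colon A\to B$ in $\iU_i$ gives a path from $A$ to $B$ along which transport is judgmentally $f$.
\end{prop}

\begin{proof}
The type $\sum_b\Id_A(a,b)$ has a trivial structure. Its component in dimension $1$ gives a path from $(a,\refl\,a)$ to any $(b,p)$, and the eliminator is transport along this path. When $(b,p)$ is $(a,\refl\,a)$, the component in dimension $2$ identifies the path with $\refl$, and $\lift$ identifies transport along $\refl$ with the identity. Function extensionality follows from $\theta_\Pi$ by eliminating the path $a_2$.

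For an equivalence $f$, the correspondence $R(a,b)=\Id_B(f\,a,b)$ is one-to-one, and we may take $(f\,a,\refl\,(f\,a))$ as the centre of $\sum_bR(a,b)$. By~\eqref{eq:glue}, transport along $\Glue_1(R,c)$ is $f$. Transport along any path is an equivalence, and being an equivalence is a proposition. Hence $\sum_B(A\simeq B)$ is a retract, up to homotopy, of the contractible type $\sum_B\Id_{\iU_i}(A,B)$. This is univalence. (The last step is an observation of Licata; see~\cite{OP}.)
\end{proof}

\section{Developments in cubical sets}

A \emph{cubical set} is a presheaf on the affine cube category. A \emph{family} over a cubical set $Z$ is a presheaf $F$ on its category of elements, and we write $Z.F$ for its total space. Families have the usual dependent sums and products, and the Hofmann--Streicher universe $\UU_i$ classifies the families with values in the $i$-th Grothendieck universe.

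Cubical sets carry the cube action $(P^IZ)(K)=Z(I\sqcup K)$. For a family $F$, let $F^=(z,u_0,u_1)$ be the set of elements of $F(z)$ with endpoints $u_0$ and $u_1$. This satisfies~\eqref{eq:ext}, so the notation of Lemma~\ref{lem:shapes} applies.

Our first lemma is the analogue of the lemma on the right adjoint in~\cite[Section~2.2]{CHS}.

\begin{lem}\label{lem:root}
For a family $B$ over $P^mZ$, there is a family $\sqrt[m]{B}$ over $Z$, of the same size, such that sections of $\sqrt[m]{B}\circ f$ are in bijection with sections of $B\circ P^mf$, naturally in $f\colon Y\to Z$.
\end{lem}

\begin{proof}
Regard $z\in Z(K)$ as a map from a representable, and let $\sqrt[m]{B}(z)$ be the set of sections of $B\circ P^mz$. This gives the bijection for representable $Y$. It extends to all $Y$ because $P^m$ preserves colimits.
\end{proof}

The functor $P^I$ also has a left adjoint $X\mapsto\cube^I\otimes X$. An element of $(\cube^I\otimes X)(K)$ is a pair $(\rho,x)$ of a map $\rho\colon K\to I$ in the cube category and an element $x\in X(K\setminus\rho(I))$. The unit sends $x\in X(L)$ to the pair of $x$ and the projection $I\sqcup L\to I$, and every element is a restriction of one of this form.

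For $Y=\cube^I\otimes X$, let $\partial Y$ consist of the pairs in which $\rho$ takes a value $0$ or $1$. This is a levelwise decidable subobject. Under the adjunction, maps $\partial Y\to Z$ correspond to maps $X\to Z^{\partial\cube^I}$.

\begin{lem}\label{lem:summands}
For $Y=\cube^I\otimes X$, we have
\[
P^JY\;\cong\;\coprod_{\pi}\cube^{I'}\otimes P^{J'}X,
\]
where $\pi$ ranges over partial injections from $I$ to $J$, and $I',J'$ are as in Section~\ref{sec:rules}. The subobject $P^J(\partial Y)$ is the sum of the boundaries of the summands. The inclusion of the summand $\pi$ is the transpose of $P^{J'}$ applied to the unit $X\to P^IY$, under the identification of $I\sqcup J'$ with $J\sqcup I'$.
\end{lem}

\begin{proof}
Let $(\rho,x)\in Y(J\sqcup K)$, and let $\pi$ be the part of $\rho$ that takes values in $J$. The rest of $\rho$ is a map $\rho'\colon K\to I'$, and $x$ lies in $X(J'\sqcup(K\setminus\rho'(I')))$. So $(\rho',x)$ is an element of $(\cube^{I'}\otimes P^{J'}X)(K)$. This is a bijection, and restriction in $K$ does not change $\pi$. The map $\rho$ takes a constant value exactly when $\rho'$ does. The last claim is the case in which $\rho'$ is a projection.
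\end{proof}

Now let $Z\to Y=\cube^n\otimes X$ be any map, with $n\geq0$. Write $\partial Z$ for the preimage of $\partial Y$, and $Z^\circ$ for the pullback of $P^nZ\to P^nY$ along the unit. An element of $Z^\circ$ is an $n$-cube in $Z$ whose proper faces lie in $\partial Z$. A family $F$ over $\partial Z$ therefore gives a family $F^\partial$ over $Z^\circ$, whose elements are compatible choices of elements of $F$ over these faces.

\begin{lem}\label{lem:extend}
\leavevmode
\begin{enumerate}
\item Let $F$ be a family over $Z$ with a section $u$ over $\partial Z$. Extensions of $u$ to $Z$ are in bijection with sections over $Z^\circ$ of the family $z\mapsto F^{(n)}(z,u(\partial z))$. The bijection is given by applying $P^n$.
\item Let $F$ be a family over $\partial Z$ and $H$ a family over $Z^\circ.F^\partial$, both in $\UU_i$. There is a family $G$ over $Z$ in $\UU_i$ that is equal to $F$ over $\partial Z$, with an isomorphism $G^{(n)}\cong H$ over $Z^\circ.F^\partial$.
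\end{enumerate}
\end{lem}

\begin{proof}
Let $z\in Z(K)$ lie over an element $(\rho,x)$ outside $\partial Y$. Then $\rho$ identifies $K$ with $n\sqcup L$, where $L$ is the complement of the image of $\rho$, and it identifies $z$ with an element $z^\circ$ of $Z^\circ(L)$. A map $f\colon K'\to K$ is of one of two kinds.
\begin{itemize}
\item It assigns a constant to no direction in the image of $\rho$. Then $zf$ is outside $\partial Z$, and $(zf)^\circ$ is the restriction of $z^\circ$ along the map that $f$ induces on the remaining directions.
\item It fixes a proper face $\Phi$ of $\cube^n$. Then $f$ factors uniquely as a map $f'$ followed by the inclusion of $\Phi\times\cube^L$, and $zf$ is the restriction along $f'$ of the $\Phi$-face of $z^\circ$.
\end{itemize}

For (1), an extension of $u$ is determined by its values at the elements $z^\circ$. Naturality for maps of the first kind says that these values form a section over $Z^\circ$. Naturality for maps of the second kind says that their boundaries are given by $u$.

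For (2), put $G(z)=F(z)$ on $\partial Z$, and $G(z)=\sum_{t\in F^\partial(z^\circ)}H(z^\circ,t)$ elsewhere. Maps of the first kind act through the restrictions of $F^\partial$ and $H$. A map of the second kind sends $(t,h)$ to $t_\Phi f'$. This is functorial because the components of $t$ are compatible and restriction in $F^\partial$ is componentwise. The boundary of $(t,h)$ is $t$, which gives the isomorphism.
\end{proof}

\begin{cor}\label{cor:theta}
The map $\theta_\Pi$ is an isomorphism in cubical sets.
\end{cor}

\begin{proof}
Let $F$ be a family over $Z$ and $G$ a family over $Z.F$. Consider a map $X\to PZ$, with transpose $Y=\cube^1\otimes X\to Z$, and sections of $\Pi(F,G)$ over its two endpoints. A section of $\Pi(F,G)^=$ over $X$ is an extension of these sections from $\partial Y$ to $Y$, or equivalently an extension of a section of $G$ from $\partial(Y.F)$ to $Y.F$. Since $(Y.F)^\circ\cong X.\bar F$, Lemma~\ref{lem:extend}(1) says that $\theta_\Pi$ is bijective on sections over $X$. As $X$ is arbitrary, it is an isomorphism.
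\end{proof}

\section{Sconing}
\label{sec:sconing}

Let $\MM$ be an observational cwf in the lowest Grothendieck universe. We first build a parametric cwf $\MM^\circ$ over $\MM$, whose types carry computability families. The observational cwf $\MM^*$ will then consist of such types together with witnesses that their filling operations are computable.

\subsection{Contexts, substitutions, types, and elements}

For a context $\Gamma$ of $\MM$, let $|\Gamma|(n)$ be the set of substitutions $1\to P^n\Gamma$. The cube action makes $|\Gamma|$ a cubical set, and $|{-}|$ is a functor that commutes strictly with the cube actions. For a type $A$ over $\Gamma$ and $\gamma\in|\Gamma|(n)$, let $|A|(\gamma)$ be the set of tuples of closed elements of the telescope $\gamma^*A^{\cube^n}$. These tuples correspond to the lifts of $\gamma$ to $|\Gamma.A|(n)$. So $|A|$ is a family over $|\Gamma|$, and we have
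\[
|A\sigma|=|A|\circ|\sigma|,\qquad|\Gamma.A|\cong|\Gamma|.|A|,\qquad|A^=|\cong|A|^=,
\]
with isomorphisms natural in $\Gamma$. The last one comes from~\eqref{eq:ext}. An element $a$ of $A$ gives a section $|a|$ of $|A|$.

We define $\MM^\circ$ by glueing along $|{-}|$, as in~\cite{CHS,KHS}.
\begin{itemize}
\item A context is a context $\Gamma$ of $\MM$ with a cubical set $X$, its \emph{total space}, and a map $X\to|\Gamma|$. A substitution is a substitution of $\MM$ with a compatible map of total spaces.
\item A type over $(\Gamma,X)$ is a pair $(A,A')$ of a type $A$ over $\Gamma$ and a family $A'$ over $X.|A|$. It has level $i$ if $A$ does and $A'$ is in $\UU_i$.
\item An element is a pair $(a,a')$ of an element $a$ of $A$ and a section $a'$ over $X$ of $x\mapsto A'(x,|a|x)$.
\item The terminal context is $(1,1)$, and context extension is $(\Gamma.A,\,X.|A|.A')$.
\item The cube action is componentwise, and $(A,A')^=$ is $A^=$ with the family
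\[
(A^=)'(x,a_0,a_0',a_1,a_1',a_2)=(A')^=((x,a_0,a_1,a_2),a_0',a_1').
\]
The isomorphism~\eqref{eq:ext} combines those of $\MM$ and of cubical sets.
\end{itemize}

We write $\Tot$ for the total space functor. Both $\Tot$ and $|{-}|$ commute with $P$ and send pullbacks of context projections to pullbacks. They therefore send the contexts of diagrams in Lemma~\ref{lem:shapes} to the corresponding cubical sets of diagrams. Two substitutions of $\MM^\circ$ are equal if they agree in $\MM$ and on total spaces.

\subsection{Type formers}

Sums and products have the usual computability families:
\begin{align*}
\Sigma(A,B)'(x,(a,b))&=\textstyle\sum_{a':A'(x,a)}B'(x,a,a',b),\\
\Pi(A,B)'(x,f)&=\textstyle\prod_{a:|A|(x)}\prod_{a':A'(x,a)}B'(x,a,a',f\,a),
\end{align*}
where $f\,a$ is given by applying $|{-}|$ to application in $\MM$. Pairing, projections, abstraction, and application are defined componentwise. The map $\theta_\Pi$ of $\MM^\circ$ lies over that of $\MM$. On computability families it is, up to the isomorphism $|A^=|\cong|A|^=$, the map $\theta_\Pi$ of cubical sets for the displayed product, taken over $X.|\Pi(A,B)|$. It is invertible by Corollary~\ref{cor:theta}.

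Let $\NN$ be the constant cubical set of natural numbers, and let $\iN'$ be the family of fibres of the map $\NN\to|\iN|$ that sends $k$ to $\suc^k\zero$. The constructors lift in the evident way. Since $P^m\NN=\NN$, the total space of $P^m(\iN,\iN')$ is again $\NN$, and $k$ lies over $(P^m\suc)^k(P^m\zero)$. The computability component of the eliminator for $P^m\iN$ is thus a section over $X\times\NN$. We define it by recursion on $k$ from the computability components of the base case and the step. The computation rules of $\MM$ make this definition well typed, and it satisfies the same rules.

Hence $\MM^\circ$ is a parametric cwf, and the projection $\MM^\circ\to\MM$ is a strict morphism.

\subsection{Computable filling}

We define $\MM^*$ to have the contexts and substitutions of $\MM^\circ$. A type of $\MM^*$ is a type $(A,A')$ of $\MM^\circ$ with a filling structure that projects to the filling structure of $A$ in $\MM$. Its level, its elements, and its context extension are those of $(A,A')$. Identity types carry the shifted filling structure, and transport is the component $m=0$.

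We give sums and products the filling structures of Lemma~\ref{lem:sigmapi}, applied in $\MM^\circ$. The projection sends these to the structures given by the same lemma in $\MM$. By the computation rules of $\MM$, those are the filling structures of the sum and the product, as required.

For $\iN$, an open box is connected, so the total spaces of the contexts of open boxes and of cubes are both $\NN$. By induction on $k$, the computation rules of $\MM$ show that the filler of the constant box on $\suc^k\zero$ is the constant cube on $\suc^k\zero$. So the identity of $\NN$ lies over $|\fil_{m,b}|$. This gives the required filling structure on $(\iN,\iN')$, and the constructors commute with it.

At this point $\MM^*$ is a parametric cwf with transport that satisfies the computation rules for sums, products, and natural numbers. The forgetful map $\MM^*\to\MM^\circ$ is a strict morphism.

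\subsection{Universes}
\label{sec:sconeU}

Fix a level $i$ and write $\iU$ for $\iU_i$. In $\MM^\circ$, let $V=(\iU,V')$ with
\[
V'(A)=\bigl(|\El|(A)\to\UU_i\bigr),
\]
and let $E=(\El,E')$ be the type over $V$ with $E'(A,A',a)=A'\,a$. Pulling back $E$ is a bijection between elements of $V$ and types of level $i$ in $\MM^\circ$.

For each $m$ and $b$, let $W_{m,b}=\Tot(E^{\obox_{m,b}})$ be the cubical set of computable open boxes. It maps to $P^{m+1}\Tot V$, and each box $w$ has an underlying box $\underline w$ in $|\El^{\obox_{m,b}}|$. Let $H_{m,b}$ be the family over $W_{m,b}$ for which $H_{m,b}(w)$ is the set of cubes in $\Tot(E^{\cube^{m+1}})$ that extend $w$ and lie over $|\fil_{m,b}|(\underline w)$.

A \emph{computable filling} on a map $f\colon Y\to\Tot V$ consists of a section of $H_{m,b}$ over the pullback of $W_{m,b}$ along $P^{m+1}f$, for each $m$ and $b$. If $f$ comes from a type of $\MM^\circ$, this is the same as a filling structure that makes it a type of $\MM^*$.

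Let $B_{m,b}$ be the dependent product of $H_{m,b}$ along $W_{m,b}\to P^{m+1}\Tot V$. We define $\iU^*=(\iU,\iU')$ by
\[
\iU'(A)=\textstyle\sum_{A':V'(A)}\prod_{m,b}\sqrt[m+1]{B_{m,b}}\,(A,A').
\]
This is a type of level $i+1$ in $\MM^\circ$. By Lemma~\ref{lem:root}, lifts of $f$ to $\Tot\iU^*$ correspond naturally to computable fillings on $f$. So the elements of $\iU^*$ correspond naturally to the types of level $i$ in $\MM^*$.

The generic type $\El^*$ is the pullback of $E$ to $\iU^*$. It is fibrant, and its iterated identity types have codes, since they are again types of level $i$ in $\MM^*$. Thus Section~\ref{sec:corr} applies to $\iU^*$ in $\MM^\circ$, and its constructions project to those for $\iU$ in $\MM$.

\subsection{Glue types}

\begin{prop}\label{prop:glue}
The type $\iU^*$ has a glueing structure in $\MM^\circ$ that projects to the glueing structure of $\iU$ and satisfies~\eqref{eq:glue}.
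\end{prop}

\begin{proof}
Fix $n\geq1$. Let $\Delta^*_n$ be the context of a boundary $\beta$ in $\iU^*$ and a one-to-one correspondence $(R,c)$ on it. Put $X=\Tot\Delta_n^*$ and $Y=\cube^n\otimes X$. Transposing $\beta$ and $|\Glue_n|$ gives compatible maps
\[
\partial Y\to\Tot\iU^*,\qquad Y\to|\iU|.
\]
We have to extend the first to a map $Y\to\Tot\iU^*$ over the second.

\emph{Step 1: the computability family.}
Let $Z=Y.|\El|$. The map $\partial Y\to\Tot V$ is a family $F$ over $\partial Z$. An element of $Z^\circ$ is a triple $(x,t,v)$, with $x$ in $X$, a boundary $t$ in $|T|$, and an interior $v$ in $|\El^{(n)}(\Glue_n(R,c),t)|$. An element $t'$ of $F^\partial(x,t,v)$ is a computability witness for $t$. Apply Lemma~\ref{lem:extend}(2) to the family
\[
(x,t,v,t')\longmapsto\bigl(\El^*(R\,t)\bigr)'\bigl(x,t,t',|\unglue_n|\,v\bigr).
\]
The result is a family over $Z$ that extends $F$, that is, a map $f\colon Y\to\Tot V$ over $|\iU|$ that extends the given map on $\partial Y$.

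The transpose of $f$ is a substitution $g\colon\Delta_n^*\to P^nV$ of $\MM^\circ$. It lies over $\Glue_n$, and its boundary is the image of $\beta$. The lemma also gives an isomorphism
\begin{equation}\label{eq:unglue}
g^*E^{(n)}(t)\cong\El^*(R\,t)
\end{equation}
over $\unglue_n$. Transfer along~\eqref{eq:unglue} provides the hypotheses of Lemma~\ref{lem:kappa} for $E$ and $g$, in the same way as for the glue fillers. This uses only the filling structures on the boundary types and on $\El^*(R\,t)$, which we already have. We obtain operators $\kappa^*_K$ in $\MM^\circ$ that project to the glue fillers $\kappa_K$ of $\MM$.

\emph{Step 2: the computable filling.}
We are given a computable filling on the restriction of $f$ to $\partial Y$, and must extend it to $Y$. Fix $m$ and $b$, and let $J=\{1,\dots,m+1\}$. By Lemma~\ref{lem:summands}, we may treat the summands $\cube^{I'}\otimes P^{J'}X$ of $P^JY$ separately. Fix the one with index $\pi$, let $L\subseteq K\subseteq\cube^N$ be as in~\eqref{eq:glue}, and let $W$ be the pullback of $W_{m,b}$ to this summand. We have a section of $H_{m,b}$ over $\partial W$, and we extend it using Lemma~\ref{lem:extend}(1).

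By Lemmas~\ref{lem:summands} and~\ref{lem:shapes}(2), we have
\[
W^\circ\cong\Tot\bigl((P^{J'}g)^*E^L\bigr).
\]
So an element $w$ of $W^\circ$ is a computable $L$-diagram, which we view as an $I'$-cube of open boxes. The given section fills the boxes on the proper faces of this $I'$-cube. Together with $w$, these fillers form a computable $K$-diagram $w^+$. Lemma~\ref{lem:extend}(1) asks, naturally in $w$, for a computable $N$-cube that extends $w^+$ and lies over $|\varphi_\pi|(\underline w)$.

We take the image of $w^+$ under $\Tot\kappa^*_K$. It extends $w^+$. The given fillers lie over those of $\MM$, so $w^+$ lies over the restriction of $|\varphi_\pi|(\underline w)$ to $K$. Our cube therefore lies over
\[
|\kappa_K|\bigl(\,|\varphi_\pi|(\underline w)|_K\bigr).
\]
By~\eqref{eq:glue} in $\MM$, this is $|\varphi_\pi|(\underline w)$, as required.

\emph{Step 3: the rules.}
The computable filling lifts $f$ to a map $Y\to\Tot\iU^*$ that extends the given map on $\partial Y$. Its transpose defines $\Glue_n\colon\Delta_n^*\to P^n\iU^*$, and~\eqref{eq:unglue} defines $\unglue_n$. Equation~\eqref{eq:glue} holds in $\MM$ by assumption. On total spaces, its left side is the section over $W^\circ$ that corresponds to our filling under Lemma~\ref{lem:extend}(1). In Step~2 we defined that section to be the right side.
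\end{proof}

\subsection{Main result}

By Theorem~\ref{thm:universe}, applied in $\MM^\circ$, the type $\iU^*$ has a filling structure. It projects to the structure given by the same theorem in $\MM$, which is the filling structure of $\iU$ by the computation rule for universes. So $\iU^*$ is a type of $\MM^*$ of level $i+1$. The computation rules for universes and glue types hold in $\MM^*$ because they hold in $\MM^\circ$, which has the same substitutions and elements. This completes the proof of the following statement.

\begin{thm}[Sconing]\label{thm:sconing}
For every observational cwf $\MM$ in the lowest Grothendieck universe, $\MM^*$ is an observational cwf, and the projection $\MM^*\to\MM$ is a morphism of observational cwfs. \qed
\end{thm}

We may take for $\MM$ the terminal observational cwf, all of whose sorts are singletons. Then $|{-}|$ is constantly $1$, and only the total spaces remain.

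\begin{cor}[Standard model]\label{cor:standard}
Cubical sets and families with filling structures form an observational cwf, in which $\iN$ is the constant cubical set of natural numbers. \qed
\end{cor}

\section{Canonicity}

\begin{thm}[Canonicity]\label{thm:canonicity}
In the initial observational cwf $\mathcal I$, every element of $\Elem(1,\iN)$ is equal to $\suc^k\zero$ for exactly one natural number $k$. More generally, every closed cube $1\to P^m\iN$ is the constant cube on a numeral. The type $\Id_\iN(\zero,\suc\,\zero)$ has no closed element.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:sconing} and initiality, the projection $\mathcal I^*\to\mathcal I$ has a section. It sends $t\colon1\to P^m\iN$ to a substitution $(1,1)\to P^m(\iN,\iN')$ over $t$. On total spaces this is a point $k$ of $\NN$. Compatibility with $t$, read in dimension $0$, says that $t=(P^m\suc)^k(P^m\zero)$. Distinct numerals have distinct images in the standard model, so $k$ is unique. The case $m=1$ now shows that there is no closed path between distinct numerals.
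\end{proof}

Together with Proposition~\ref{prop:univalence}, this proves the theorem stated in the introduction. The proof uses neither excluded middle nor choice. The rules are recursively enumerable, so the numeral can be computed from the term.

\section{Extensions}

\subsection{Identity types that compute by equations}
\label{sec:strict}

So far an identity type is only isomorphic to its description, as in Narya. The earlier proposals~\cite{AK,AKS} ask for equalities. Call an observational cwf \emph{strict} if the source and target of each of $\theta_\Sigma$, $\theta_\Pi$, and $\unglue_n$ are equal types, and these maps are identities. Strict observational cwfs again have an initial object. To treat them, we let a type carry a choice of all its iterated identity types, following an idea from~\cite{Shulman}.

\begin{thm}\label{thm:strict}
Theorem~\ref{thm:canonicity} holds for the initial strict observational cwf.
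\end{thm}

\begin{proof}
Let $\MM$ be strict. A \emph{presented type} over a context $\Gamma_0$ of $\MM^\circ$ is a sequence of types $A_m$ of $\MM^\circ$ with isomorphisms $A_{m+1}\cong(A_m)^=$ that project to identities in $\MM$. Here $A_0$ is a type over $\Gamma_0$, and $A_{m+1}$ has the same context as $(A_m)^=$. It has level $i$ if all its terms do.

Presented types form a cwf $\MM^\sharp$ with the same contexts and cube action as $\MM^\circ$. Substitution is termwise, elements and context extension are those of $A_0$, and $(-)^=$ is the shift. A closed type $A$ of $\MM^\circ$, such as $\iN$, is given the presentation $A_m=A^{(m)}$.

For sums, and then for products, we define the terms of the presentation by recursion on $m$, for all arguments at once. Term $0$ of $\Sigma(A,B)$ is $\Sigma(A_0,B_0)$. Term $m+1$ is term $m$ of the target of $\theta_\Sigma$, formed in $\MM^\sharp$. The first isomorphism is composed of $\theta_\Sigma$ in $\MM^\circ$ and the first isomorphisms of $A$ and $B$. It projects to an identity because $\MM$ is strict. The later isomorphisms come from the recursion. Products are treated in the same way, using $\theta_\Pi$. Stability under substitution follows by induction on $m$. Thus $\MM^\sharp$ is a parametric cwf in which $\theta_\Sigma$ and $\theta_\Pi$ are identities, with a strict morphism to $\MM$.

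We now repeat the construction of $\MM^*$ with $\MM^\sharp$ in place of $\MM^\circ$. The equations for identity types of sums and products respect filling structures, since Lemma~\ref{lem:sigmapi} defines those structures by transfer along $\theta_\Sigma$ and $\theta_\Pi$. Two changes are needed.

First, $V$ must classify presented types. By composing isomorphisms, a presentation of $A_0$ amounts to a choice, for each $m\geq1$, of a family with an isomorphism to $(A_0^{(m)})'$. If $A_0$ is classified by $f\colon X\to\Tot V$, such a choice in $\UU_i$ is a section of $D_m\circ P^mf$, for a fixed family $D_m$ over $P^m\Tot V$ in $\UU_{i+1}$. Namely, $D_m$ is the dependent product, over all computable boundaries and all interiors in $|\El^{(m)}|$, of the set of elements of $\UU_i$ equipped with an isomorphism to $(E^{(m)})'$. We replace $V'$ by its sum with $\prod_{m\geq1}\sqrt[m]{D_m}$. By Lemma~\ref{lem:root}, the result classifies presented types.

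Second, at the end of Step~1 of Proposition~\ref{prop:glue}, we must extend these choices from $P^m(\partial Y)$ to $P^mY$. This is a levelwise decidable subobject. Outside it we take the sets of the family $(E^{(m)})'$ itself, and we transfer the restriction maps along the given isomorphisms. We make one exception. For $m=n+l$, consider the summand $P^lX$ of $P^mY$ on which $\pi$ is the inclusion of the first $n$ directions. It does not meet $P^m(\partial Y)$, so the choice there is free. We choose term $l$ of the presented type $\El^*(R\,t)$, with the isomorphism induced by~\eqref{eq:unglue}. This is allowed because $\unglue_n$ is an identity in $\MM$.

With this choice, the source and target of $\unglue_n$ are equal as presented types, and $\unglue_n$ is the identity. Steps~2 and~3 are unchanged. The filling structures of the two types agree by the instances of~\eqref{eq:glue} for the same injections $\pi$: there $I'$ is empty, the direction of the lid lies in $J'$, and $\kappa_K$ is the filler of $\El^*(R\,t)$.

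We obtain a strict observational cwf over $\MM$ with the same computability family on $\iN$. The proofs of Corollary~\ref{cor:standard} and Theorem~\ref{thm:canonicity} apply to it.
\end{proof}

In the strict theory, the correspondence underlying $\Glue_1(R,c)$ is judgmentally $R$, and its transports and lifts are judgmentally the centres of $c$. The contracting homotopies in $c$ are recovered only up to a path.

\subsection{The circle}
\label{sec:circle}

A \emph{circle} in an observational cwf is a closed type $\Sone$ of level $0$, with closed elements $\base:\Sone$ and $\lp:\Id_{\Sone}(\base,\base)$, and the following eliminator. Given a type $C$ over the context $\Sone$ and closed elements $b:C(\base)$ and $l:\Id^C_{\lp}(b,b)$, we have a section $\Sone\to\Sigma(\Sone,C)$. It sends $\base$ to $(\base,b)$ and $\lp$ to $(\lp,l)$, and it commutes with every $\fil_{m,b}$.

Elimination with parameters is derivable. Let $D$ be the closed type of triples $d=(Q,b,l)$ with $Q\colon\Sone\to\iU_i$, $b:Q(\base)$, and $l:\Id^Q_{\lp}(b,b)$. Take $C(z)=\prod_{d:D}Q(z)$, with the function $d\mapsto b$ over $\base$. By $\theta_\Pi$, a loop on this function over $\lp$ is a function of a path in $D$. By path induction it suffices to define it on $\refl\,d$, where we take $l$. The resulting eliminator computes judgmentally on $\base$ and up to a path on $\lp$, as in~\cite{UF}.

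\begin{thm}
Theorems~\ref{thm:canonicity} and~\ref{thm:strict} hold for the theories extended by a circle.
\end{thm}

\begin{proof}
We construct a circle in $\MM^*$ over that of $\MM$. Call a cubical set an \emph{algebra} if it is equipped with a vertex, a loop at that vertex, and an extension operator for each $\obox_{m,b}$. This is a finitary essentially algebraic notion, so there is an initial algebra $Z$ in the lowest universe~\cite{PV}. The cubical set $|\Sone|$ is an algebra. Let $(\Sone)'$ be the family of fibres of the algebra map $Z\to|\Sone|$. The algebra structure of $Z$ gives the constructors and a filling structure over those of $\MM$.

Given $C,b,l$ in $\MM^*$, the total space of $\Sigma(\Sone,C)$ is an algebra. Its projection to $Z$ is an algebra map, by the construction of filling in sums, and so is its map to $|\Sigma(\Sone,C)|$. Initiality gives an algebra map from $Z$ to this total space, and this map is a section. The eliminator of $\MM$ also induces an algebra map, so by uniqueness the section lies over it. This defines the eliminator in $\MM^*$, with its equations.
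\end{proof}

\section*{Conclusion}

We have shown that univalence can compute in a type theory with no interval, in which identity types are explained by the type formers. The step beyond the one-dimensional rules is to introduce cubes of every dimension in the universe by one-to-one correspondences. This makes the universe fibrant, and it leads to computation rules that match the decomposition of Lemma~\ref{lem:summands} summand by summand.

Normalization for open terms remains open, and with it the correctness of a type checking algorithm. We have also not treated general inductive types, or higher inductive types with parameters such as pushouts. The argument for the circle does not cover the latter, since freely adding fillers over a universe of parameters need not preserve size.

\end{document}
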